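# Reasonable bounds in the polynomial Szemerédi theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_1,\dots,P_m$ be arbitrary distinct nonzero integer polynomials with zero constant term. We show that a subset of $\{1,\dots,N\}$ with no nontrivial progression $x,x+P_1(y),\dots,x+P_m(y)$ has size $O(N\exp(-(\log\log\log\log N)^c))$. This answers a question of Gowers. The bound holds more generally for every jointly intersective family in any number of variables, that is, for every family for which the bound $o(N)$ is true. For linearly independent polynomials, three logarithms suffice.

## 1. Introduction

Let $P_1,\dots,P_m\in\mathbb Z[y_1,\dots,y_k]$ be distinct and nonzero, and put $P_0=0$. Let $r_P(N)$ be the largest size of a subset of $[N]=\{1,\dots,N\}$ containing no configuration
$$x,\ x+P_1(y),\ \dots,\ x+P_m(y)\qquad(x\in\mathbb Z,\ y\in\mathbb Z^k)\tag{1.1}$$
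with distinct terms. Bergelson and Leibman [BL] proved that $r_P(N)=o(N)$ if all $P_i(0)=0$. Bergelson, Leibman and Lesigne [BLL] extended this to *jointly intersective* families: those such that for every $q\ge1$ some $y\in\mathbb Z^k$ has $q\mid P_i(y)$ for all $i$. The multiples of $q$ show that this condition is necessary.

These proofs are ergodic and give no bounds. Gowers [G2, Problem 11.4] asked for a quantitative version. The accepted goal is a "reasonable" bound, one involving a bounded number of iterated logarithms; see [P2, Problem 3.3]. Such bounds have been known only for special families. Write $\log_j$ and $\exp_j$ for $j$-fold iterates.

- **Linear polynomials.** Gowers [G1] obtained the density bound $(\log_2N)^{-c}$, and Leng, Sah and Sawhney [LSS2] obtained $\exp(-(\log_2N)^c)$. A quasipolynomial bound is announced in [O1].
- **Two-term patterns.** See [GS, A+] and their references. A power saving for square differences is announced in [O2].
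- **Homogeneous polynomials of equal degree.** Prendiville [Pr2] obtained $(\log_2N)^{-c}$.
- **Distinct degrees.** Following [PP], Peluse [P1] obtained $(\log_2N)^{-c}$. Shao and Wang [SW] improved this to $(\log N)^{-c}$.
- **Arithmetic progressions with polynomial difference.** Peluse, Sah and Sawhney [PSS] treated three terms with difference $y^2-1$. Altman and Sawhney [AS] obtained $(\log_3N)^{-c}$ for any length and any difference $P(y)$ with $P(0)=0$. See also [KMTT].
- **The pattern $x,x+y,x+2y,x+y^3$.** Bychawski, Głowacki and Spyrydonov [BGS] recently obtained $\exp(-(\log_3N)^c)$. They describe $x,x+y,x+2y,x+y^2$ as out of reach.

We treat all families.

**Theorem 1.1.** *If $P_1,\dots,P_m$ are jointly intersective, in particular if they have zero constant term, then there is $c=c(P)>0$ such that, for large $N$,*
$$r_P(N)\ll_P N\exp\big(-(\log_4N)^c\big).$$

**Theorem 1.2.** *If in addition $P_1,\dots,P_m$ are linearly independent, then*
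$$r_P(N)\ll_P N\exp\big(-(\log_3N)^c\big).$$

Theorem 1.2 covers the class which, as explained in [P1, Section 3], the degree-lowering argument of that paper does not reach. For most of the special families listed above, the known bounds remain stronger than ours.

Applying Theorem 1.1 to the largest colour class gives a bound of fixed tower height in the polynomial van der Waerden theorem. The best general bound we know of was Shelah's primitive recursive one [Sh].

**Corollary 1.3.** *Let $P$ be jointly intersective. If $N\ge\exp_4((\log 10r)^{C(P)})$, then every $r$-colouring of $[N]$ contains a monochromatic configuration (1.1) with distinct terms.*

### The method

The usual density increment passes to a progression whose common difference is much larger than its length. Such a progression may contain no configuration (1.1) at all. We avoid this with two ideas.

The first is to linearise along the moment curve $\nu(x)=(x,x^2,\dots,x^s)$. The linear span of the tuples $(\nu(x+P_i(y)))_i$ is a translation-invariant linear pattern in $\mathbb R^s$ with *matrix* coefficients, and it always has finite complexity. For $x,x+y,x+2y,x+y^2$ and $s=2$ it is
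$$v,\quad v+h,\quad v+2h+2Jh',\quad v+h',\qquad J(a,b)=(0,a).$$
The matrices record relations between different degrees, which obstruct transference to scalar linear patterns. Matrix patterns are dilation invariant, so density increments apply to them (Section 4). Mapping them at random into a nilpotent Lie algebra gives a lower bound for the polynomial count on a nilmanifold that is independent of the nilmanifold (Section 5).

The second idea is an energy increment that changes scale and modulus at every step (Section 6). It needs only weak local control by Gowers norms (Section 3), with no concatenation or degree lowering. We keep track of a Lie algebra of polynomials containing the current polynomial sequence. Unlike a filtration, this can record relations between different degrees.

Comparing polynomial and linear patterns through nilmanifolds goes back to [F, Lb, K, PSS, AS], and working with polynomial sequences in the Lie algebra appears in [Al]. Section 3 is the PET induction of [BL]. Section 4 adapts the argument of [GT1, LSS2] to matrix progressions, whose four-term case was treated in [Pr1]. The sampling in Section 5 is in the spirit of Varnavides [V], and the factorisation in Section 6 is modelled on [GT2]. The substantial results we quote are Theorems A, B and C below.

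### Conventions

We write $|\cdot|$ for the sup norm and $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$. Constants may depend on $P$ and on other fixed data, such as nilpotency step, degrees and numbers of variables. They never depend on the dimension $d$ of a Lie algebra. As usual, $\|f\|_{U^t[N]}=\|f1_{[N]}\|_{U^t(G)}/\|1_{[N]}\|_{U^t(G)}$ with $G=\mathbb Z/2^tN\mathbb Z$.

We use four elementary facts. First, a nonzero polynomial of bounded degree vanishes on an $O(1/H)$ proportion of a discrete cube of side $H$.

Second, let $G$ be a finite abelian group, and suppose $|b_l|\le1$ and $b_l$ does not depend on $h_l$. By Cauchy–Schwarz,
$$\Big|\mathbb E_{h\in G^t}\,g(h_1+\dots+h_t)\prod_{l=1}^t b_l(h)\Big|\le\|g\|_{U^t(G)}.\tag{1.2}$$

Third, if $g=O(1)$ on $[L]^r$ and $qL'\le L/2$, then
$$\mathbb E_{a\in[L-qL']^r}\,\mathbb E_{n\in[L']^r}\,g(a+qn)=\mathbb E_{[L]^r}\,g+O(qL'/L).\tag{1.3}$$

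Fourth, let $\operatorname{clip}(t)=\min(1,\max(0,t))$. If $0\le f,\phi\le1$, $|\psi|\le1$ and $\mathbb E(f-\phi)\psi\ge\rho>0$, then
$$\mathbb E\big(f-\operatorname{clip}(\phi+\rho\psi)\big)^2\le\mathbb E(f-\phi-\rho\psi)^2\le\mathbb E(f-\phi)^2-\rho^2.\tag{1.4}$$
Energy increments of this kind are used in [TTV].

## 2. Nilsequences in exponential coordinates

### 2.1. Definitions

Fix $s\ge1$. Throughout, $\mathfrak g$ is $\mathbb R^d$ with a Lie bracket that is nilpotent of step at most $s$ and has rational structure constants. It is a group under $X*Y=\log(\exp X\exp Y)$, and the inverse of $X$ is $-X$. By the Baker–Campbell–Hausdorff (BCH) formula, $X*Y$ is $X+Y$ plus a fixed rational combination of iterated brackets.

For $M\ge2$ we write
$$M^\flat\ \text{ for a bound of the form }M^{(2d)^{O(1)}},\qquad M^\sharp\ \text{ for a bound of the form }M^{\exp((2d)^{O(1)})}.$$
The implied constants may change between occurrences. A hypothesis such as $N\ge M^\sharp$ means that $N$ exceeds a suitable bound of this form.

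The *height* of a reduced fraction $a/b$ is $\max(|a|,|b|)$. A subspace has height at most $M$ if it is spanned by vectors whose entries are rationals of height at most $M$. In spaces of dimension $O(d)$, Cramer's rule shows that sums, brackets, images and kernels formed from data of height at most $M$ have height at most $M^\flat$. Likewise, a linear map $\Theta$ given by such data has a generalised inverse $\sigma$, meaning $\Theta\sigma\Theta=\Theta$, of height at most $M^\flat$.

**Definition.** Let $F:\mathfrak g\to[-1,1]$. The pair $(\mathfrak g,F)$ has *complexity at most $M$* if the structure constants have height at most $M$ and there is an integer $1\le D\le M$, called a *period*, such that
$$F(X*Z)=F(X),\qquad|F(Y*X)-F(X)|\le M|Y|\qquad(X,Y\in\mathfrak g,\ Z\in D\mathbb Z^d).$$
A *nilsequence* is a function $F\circ p$, where $p:\mathbb Z^r\to\mathfrak g$ is a polynomial of bounded degree.

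**Definition.** Let $\mathfrak l$ be a rational subspace of the space of polynomials in $\mathfrak g[x]$ of degree at most $s$. We call $\mathfrak l$ *admissible* if it is closed under

- pointwise brackets,
- the translations $\ell\mapsto\ell(a+\cdot)$ for $a\in\mathbb R$, and
- the map sending $\ell$ to the constant polynomial $\ell(0)$.

An admissible $\mathfrak l$ is a group under pointwise $*$. The space $\mathfrak l(0)=\{\ell(0):\ell\in\mathfrak l\}$ contains all values, and hence all coefficients, of all members of $\mathfrak l$. Direct sums of admissible spaces are admissible. So is $\{\ell(Q\,\cdot):\ell\in\mathfrak l\}$ for rational $Q\neq0$.

**Lemma 2.1.** *Let $(\mathfrak g,F)$ have complexity at most $M$, and let $1\le q\le M$ be an integer.*

1. *If $|\xi|\le M$ and $\zeta\in q^{-1}\mathbb Z^d$, then $X\mapsto F(\xi*X*\zeta)$ has complexity at most $M^\flat$.*
2. *There is an integer $1\le Q\le M^\flat$ such that $F(X*\gamma(Qn))=F(X*\gamma(0))$ for all $X\in\mathfrak g$, all $n\in\mathbb Z$ and all $\gamma\in\mathfrak g[x]$ with coefficients in $q^{-1}\mathbb Z^d$.*

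*Proof.* We have $\xi*Y=(\exp(\operatorname{ad}\xi)Y)*\xi$ and $Z*\zeta=\zeta*(\exp(-\operatorname{ad}\zeta)Z)$. The entries of $\exp(\operatorname{ad}\xi)$ have size at most $M^\flat$, and those of $\exp(-\operatorname{ad}\zeta)$ have a common denominator at most $M^\flat$. This proves (1).

The polynomial $(-\gamma(0))*\gamma(x)$ has zero constant term. By BCH, its coefficients have a common denominator $Q_0\le M^\flat$ that does not depend on $\gamma$. Take $Q=DQ_0$. ∎

**Lemma 2.2.** *Let $c_s$ be a common denominator of the BCH coefficients in step $s$. Let $X_1,\dots,X_n$ be a basis of a nilpotent Lie algebra of step at most $s$, with $[X_i,X_j]\in c_s\sum_{l>\max(i,j)}\mathbb ZX_l$. Then $\sum_i\mathbb ZX_i$ is a group under $*$, and it equals $\{t_1X_1*\dots*t_nX_n:t\in\mathbb Z^n\}$.*

*Proof.* Closure follows from BCH. If $X=\sum_{i\ge j}a_iX_i$ with $a_i\in\mathbb Z$, then $(-a_jX_j)*X\in\sum_{i>j}\mathbb ZX_i$. Now induct. ∎

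We recall the standard terminology; see [GT2] or [Le, Section 2]. A filtered nilmanifold $G/\Gamma$ of complexity at most $M$ has a Mal'cev basis $X_1,\dots,X_d$ with the following properties:

- The structure constants have height at most $M$, and $[X_i,X_j]$ involves only the $X_l$ with $l>\max(i,j)$.
- Each term $\log G_j$ of the filtration is spanned by a final segment of the basis.
- $\Gamma=\{\prod_i\exp(t_iX_i):t\in\mathbb Z^d\}$.

The metric is the largest right-invariant one for which $\prod_i\exp(t_iX_i)$ is within $|t|$ of the identity. The polynomial sequences are the maps $n\mapsto\exp(\sum_ja_jn^j)$ with $a_j\in\log G_j$. Lipschitz norms include the sup norm.

Now let $(\mathfrak g,F)$ have complexity at most $M$, and let $\mathfrak h\subset\mathfrak g$ be a subalgebra of height at most $M$. Choose a basis of $\mathfrak h$, of height at most $M^\flat$, in which each term of the lower central series is spanned by a final segment. After multiplication by an integer at most $M^\flat$, the basis lies in $D\mathbb Z^d$ and satisfies the hypothesis of Lemma 2.2.

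It is then a Mal'cev basis for a nilmanifold $\mathfrak h/\Gamma$ of complexity at most $M^\flat$. The function $F$ descends to $\mathfrak h/\Gamma$. It has Lipschitz norm at most $M^\flat$ there, since
$$|F(t_1X_1*\dots*t_nX_n*X)-F(X)|\le M\sum_i|t_i||X_i|.$$
We write $\int_{\mathfrak h}F$ for its integral against Haar probability measure. Any two such lattices are commensurable, so this does not depend on the choices made.

### 2.2. Quoted results

**Theorem A** (Leng–Sah–Sawhney [LSS1, Theorem 1.2]). *Let $0<\delta\le1/10$, $|f|\le1$ and $\|f\|_{U^{s+1}[N]}\ge\delta$. Then there are a nilmanifold $G/\Gamma$ of degree $s$ and dimension at most $\log^{O(1)}(1/\delta)$, a polynomial sequence $g$ and a function $F$ with $|\mathbb E_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}|\ge\epsilon$. Here $1/\epsilon$, the complexity of $G/\Gamma$ and $\|F\|_{\rm Lip}$ are at most $\exp(\log^{O(1)}(1/\delta))$.*

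**Theorem B** (Green–Tao [GT2, Theorem 2.9], with the dependence on dimension from Tao–Teräväinen [TT, Theorem A.3]). *Let $0<\delta<1/2$. Let $G/\Gamma$ have bounded degree, dimension at most $d$ and complexity at most $1/\delta$. Suppose that a polynomial sequence $g$ and a Lipschitz function $F$ satisfy*
$$\Big|\mathbb E_{t\in[T]}F(g(t)\Gamma)-\int F\Big|>\delta\|F\|_{\rm Lip}.$$
*Then there is a nonzero continuous homomorphism $\eta:G\to\mathbb R$, taking integer values of size at most $K=\delta^{-\exp((2d)^{O(1)})}$ on the elements $\exp X_i$, such that $\eta(g(t))=\sum_j\beta_j\binom tj$ with $\|\beta_j\|\le KT^{-j}$ for all $j\ge1$.*

**Theorem C** (Schmidt; this form is [LSS2, Proposition 2.2], following [GT1, Appendix A]). *For fixed $j\ge1$ and real $\theta_1,\dots,\theta_d$,*
$$\min_{1\le q\le L}\max_i\|q^j\theta_i\|\ll dL^{-c/d^2}.$$

### 2.3. Consequences

**Lemma 2.3.** *For $0<\delta\le1/10$ there is $\rho=\rho(\delta)\ge\exp(-\log^{O(1)}(1/\delta))$ with the following property. If $f:[N]\to[-1,1]$ and $\|f\|_{U^{s+1}[N]}\ge\delta$, then there are a pair $(\mathfrak g,F)$ of dimension and complexity at most $1/\rho$, an admissible $\mathfrak l$ of height $1$, and $p\in\mathfrak l$, such that $\mathbb E_{n\in[N]}f(n)F(p(n))\ge\rho$.*

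*Proof.* Apply Theorem A, and identify $\mathfrak g=\log G$ with $\mathbb R^d$ using the Mal'cev basis. Replace $F$ by plus or minus its real or imaginary part, divide by the Lipschitz norm, and pull back to $\mathfrak g$.

Let $D$ be $c_s$ times a common denominator of the structure constants. Then $D\le\exp(\log^{O(1)}(1/\delta))$. Lemma 2.2, applied to the basis $DX_i$, gives $\exp(D\mathbb Z^d)\subset\Gamma$. Writing $\exp Y=\exp(Y/n)^n$ and letting $n\to\infty$ shows that $\exp Y$ is within $|Y|$ of the identity. This gives our Lipschitz condition.

Finally, take $\mathfrak l=\{\sum_{j\le s}a_jx^j:a_j\in\log G_j\}$ and $p=\log g$. ∎

We need Theorem B on boxes $\Omega=[N_1]\times\dots\times[N_r]$, with $r$ fixed. For a multi-index $j$ write $N^j=\prod_iN_i^{j_i}$. We first prove a standard lemma of Vinogradov type.

**Lemma 2.4.** *Let $\theta(n)=\sum_j\theta_jn^j$ be a real polynomial of bounded degree. Let $0<\delta\le1/2$, $0<\epsilon\le\delta^C$ and $\min N_i\ge\delta^{-C}$. Suppose $\|\theta(n)\|\le\epsilon$ for at least $\delta|\Omega|$ points $n\in\Omega$. Then some integer $1\le q\le\delta^{-O(1)}$ satisfies $\|q\theta_j\|\le\delta^{-O(1)}\epsilon N^{-j}$ for all $j$, including $j=0$.*

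*Proof.* Let $r=1$. By the Erdős–Turán inequality, $|\mathbb E_n\exp(2\pi ih\theta(n))|\ge\delta^{O(1)}$ for some $1\le h\le\delta^{-O(1)}$. Weyl's inequality [P1, Lemma 7.1] then gives $q\le\delta^{-O(1)}$ with $\|q\theta_j\|\le\delta^{-O(1)}N^{-j}$ for $j\ge1$.

Thus $q\theta$ is congruent modulo $\mathbb Z[n]$ to a polynomial $\sigma$ with $|\sigma|\le\delta^{-O(1)}$ on $[N]$. By pigeonholing, after adding an integer to $\sigma$ we have $|\sigma(n)|\le q\epsilon$ for at least $\delta^{O(1)}N$ values of $n$. Choose $\deg\theta+1$ of these that are $\delta^{O(1)}N$-separated, and apply Lagrange interpolation.

For $r>1$, write $\theta=\sum_j\vartheta_j(n')n_r^j$. The case $r=1$ applies, with $\delta/2$ in place of $\delta$, for at least a $\delta/2$ proportion of the $n'$. Pigeonhole the value of $q$, and apply the induction hypothesis to each $q\vartheta_j$. Then multiply together all the integers obtained. ∎

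**Lemma 2.5.** *Let $(\mathfrak g,F)$ have complexity at most $M$, let $\mathfrak h$ be a subalgebra of height at most $M$, and let $p:\mathbb Z^r\to\mathfrak h$ be a polynomial of bounded degree. Suppose that $T=\min N_i\ge M^\sharp$ and*
$$\Big|\mathbb E_{n\in\Omega}F(p(n))-\int_{\mathfrak h}F\Big|>1/M.$$
*Then there is a linear form $\eta$ on $\mathbb R^d$, with integer coefficients of size at most $M^\sharp$, such that:*

1. *$\eta$ vanishes on $[\mathfrak h,\mathfrak h]$ but not on $\mathfrak h$;*
2. *for every $n\in\mathbb Z^r$ with all $|n_i|\le N_i$, every nonconstant coefficient of the polynomial $\eta(p(n+\cdot))$ is within $T^{-c}$ of an integer.*

*Proof.* Fix a bounded integer $e>\max(1,\deg p)$. Put $\omega(t)=(t,t^e,\dots,t^{e^{r-1}})$ and $T_0=\lfloor T^{1/e^r}\rfloor$. For $t\in[T_0]$, shifting $\Omega$ by $\omega(t)$ changes the average by $O(T^{-1/2})$. So for at least a $1/(8M)$ proportion of $n\in\Omega$,
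$$\Big|\mathbb E_{t\in[T_0]}F(p(n+\omega(t)))-\int_{\mathfrak h}F\Big|\ge\frac1{4M}.$$

The map $t\mapsto p(n+\omega(t))$ is a polynomial sequence for the filtration that repeats each term of the lower central series of $\mathfrak h$ exactly $e^r$ times. Apply Theorem B on $\mathfrak h/\Gamma$. The resulting homomorphism is a linear form on $\mathfrak h$ satisfying (1). Multiply it by an integer at most $M^\flat$, so as to extend it to an integer form $\eta$ on $\mathbb R^d$ and to pass from binomial coefficients to monomials.

All nonconstant coefficients of $t\mapsto\eta(p(n+\omega(t)))$ are now within $M^\sharp/T_0$ of integers. Distinct monomials of degree less than $e$ become distinct powers of $t$ under $\omega$. So these are precisely the nonconstant coefficients of $\eta(p(n+\cdot))$.

There are at most $M^\sharp$ possibilities for $\eta$, so one of them works for a $1/M^\sharp$ proportion of $n\in\Omega$. Each coefficient of $\eta(p(n+\cdot))$ is a polynomial in $n$. Apply Lemma 2.4 to each nonconstant coefficient, and multiply $\eta$ by the resulting integers. This gives (2) with the bound $M^\sharp/T_0\le T^{-c}$. ∎

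**Corollary 2.6.** *Let $(\mathfrak g,F)$ have finite complexity. Let $J:\mathbb R^r\to\mathfrak g$ be a rational linear map whose image generates the subalgebra $\mathfrak h$. Then*
$$\lim_{R\to\infty}\mathbb E_{n\in[R]^r}F(\sqrt2\,Jn)=\int_{\mathfrak h}F.$$

*Proof.* Here all constants may depend on all the data. If the claim fails, Lemma 2.5 applies with a fixed $M$ for arbitrarily large $R$. Some $\eta$ occurs infinitely often, so $\sqrt2\,\eta\circ J$ has integer coefficients. Since $\eta\circ J$ is rational, it is zero. Thus $\eta$ vanishes on $\operatorname{im}J+[\mathfrak h,\mathfrak h]=\mathfrak h$, a contradiction. ∎

## 3. Control by local Gowers norms

In the next lemma it is important that neither $s$ nor the final lower bound depends on the coefficients of the polynomials.

**Lemma 3.1.** *Fix $m,k$ and a bound on the degrees. There are $s,C\ge1$ with the following property. Let $R_0,\dots,R_m\in\mathbb Z[z_1,\dots,z_k]$ have nonconstant pairwise differences and coefficients of size at most $M$. Let $1/M\le\delta\le1/2$, $T\ge M^C$ and $H=\lfloor T^{1/2}\rfloor$. Let each $f_i:\mathbb Z\to[-1,1]$ be supported on at most $N$ points, and suppose*
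$$\Big|\sum_{x\in\mathbb Z}\mathbb E_{z\in[T]^k}\prod_{i=0}^mf_i(x+R_i(z))\Big|\ge\delta N.\tag{3.1}$$
*Then for each $j$ there is an integer $1\le Q\le M^C$ with*
$$\sum_{a\in\mathbb Z}\|f_j(a+Q\,\cdot)\|_{U^{s+1}[H]}\ge\delta^CN.$$

*Proof.* Call the factor $f_j$ and its polynomial *marked*. Choose $i\ne j$ maximising $\deg(R_j-R_i)$, and subtract $R_i$ from every polynomial by shifting $x$. After relabelling, $R_0=0$ and the marked polynomial $R_m$ has the maximal degree $e$.

**Reduction step.** Suppose $e\ge2$. Let $H_0$ be a large constant times $\delta^{-2}$. Shifting $z$ by $h\in[H_0]^k$ changes the sum in (3.1) by $O(H_0N/T)$. Average over $h$ and apply Cauchy–Schwarz in $(x,z)$ to get
$$\mathbb E_{h,h'\in[H_0]^k}\sum_x\mathbb E_z\prod_{i=1}^mf_i(x+R_i(z+h))\,f_i(x+R_i(z+h'))\ge\delta^2N/4.$$
All but an $O(1/H_0)$ proportion of the pairs $(h,h')$ satisfy both of the following:

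- $R_i(z+h)-R_l(z+h')$ is nonconstant in $z$ whenever $i\neq l$;
- $R_i(z+h)-R_i(z+h')$ has degree $\deg R_i-1$ whenever $\deg R_i\ge2$.

Indeed, each condition follows from the nonvanishing of a nonzero polynomial in $(h,h')$. For the first, note that it holds at $h=h'=0$. For the second, the relevant homogeneous part is the derivative of the leading form of $R_i$ in the direction $h-h'$.

The sum over $x$ is always at most $N$, so we can fix such a pair for which it is at least $\delta^2N/8$. For each linear $R_i$, merge its two factors into a single function of $x+R_i(z+h)$.

Choose $i_0\ge1$ so that $R_{i_0}$ has the least degree $e_0$. If $e_0=e$, choose $R_{i_0}$ with leading form different from that of $R_m$ if possible, and otherwise take $i_0=m$. Mark the factor $f_m(x+R_m(z+h'))$, and subtract $R_{i_0}(z+h)$ from every polynomial.

The new family has at most $2m$ members, contains $0$, and has nonconstant pairwise differences. The marked function is unchanged, and its polynomial still has maximal degree. That degree is $e-1$ if $R_1,\dots,R_m$ all had the same leading form, and $e$ otherwise.

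Let $w_n$ be the number of distinct leading forms of degree $n$ in the family. The step preserves $w_n$ for $n>e_0$ and lowers $w_{e_0}$ by one. So $(\dots,w_2,w_1)$ decreases lexicographically, while the size of the family at most doubles. By König's lemma, the number of steps is $O(1)$.

**The linear case.** We arrive at (3.1) with $\delta^{O(1)}$ in place of $\delta$, for a family $c_i\cdot z+c_i'$ with $0\le i\le n=O(1)$. The $c_i\in\mathbb Z^k$ are distinct and have size at most $M^{O(1)}$. Let $n$ be the marked index, and fix $s\ge1$ at least as large as every possible $n$.

Choose $1\le Q\le M^{O(1)}$ divisible by a nonzero coordinate of each $c_n-c_i$ with $i<n$. Then there are $u_i\in\mathbb Z^k$ with $|u_i|\le Q$ and $(c_n-c_i)\cdot u_i=Q$. Let $i(0),\dots,i(s)$ list all the unmarked indices, with repetitions. Substitute
$$z\mapsto z+\sum_lh_lu_{i(l)},\qquad x\mapsto x-\sum_lh_l\,c_{i(l)}\cdot u_{i(l)},$$
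and average over integers $1\le h_l\le H/(s+1)$. The error is $O(QHN/T)$, which is negligible.

The marked factor becomes $f_j(a+Q(h_0+\dots+h_s))$, where $a=x+c_n\cdot z+c_n'$. Every other factor is independent of some $h_l$. Apply (1.2) in $\mathbb Z/2^{s+1}H\mathbb Z$, absorbing the cutoffs on the $h_l$ into the functions $b_l$. It shows that the average over $h$ is $O(\|f_j(a+Q\,\cdot)\|_{U^{s+1}[H]})$. Summing over $x$ and averaging over $z$ finishes the proof. ∎

## 4. Matrix progressions

**Proposition 4.1.** *Fix $m\ge1$ and homomorphisms $B_0=0,B_1,\dots,B_m:\mathbb Z^b\to\mathbb Z^r$ such that*

*(i) $B_i-B_j$ has rank $r$ for $i\ne j$;*

*(ii) the map $w\mapsto(B_iw)_i$ has an integer left inverse.*

*Fix a nonzero homogeneous polynomial $\Pi$ in $b$ variables. Let $0<\alpha\le1/10$ and $L\ge\exp_2(\log^C(1/\alpha))$. Then for every $S\subset[L]^r$ of density at least $\alpha$, there are $v\in\mathbb Z^r$ and $w\in\mathbb Z^b$ with $\Pi(w)\ne0$ and $v+B_iw\in S$ for all $i$.*

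We first turn correlation with a nonnegative nilsequence into a bias on a subgrid.

**Lemma 4.2.** *Let $F\circ p$ be a nilsequence on $\mathbb Z^r$ of dimension $d$ and complexity at most $M$, with $F\ge0$. Let $L\ge M^\flat$, and let $g:[L]^r\to[-1,1]$ satisfy $\mathbb E_n\,g(n)F(p(n))\ge1/M$. Then $g$ has positive mean on a grid $a+q[L']^r\subset[L]^r$ with $L'\ge L^{(2d)^{-O(1)}}$.*

*Proof.* Suppose $p$ takes values in a term $\mathfrak h$ of the derived series of $\mathfrak g$, and has degree at most $j$ modulo $[\mathfrak h,\mathfrak h]$. Fix a basis of $\mathfrak h$ in $D\mathbb Z^d$ with entries of size at most $M^\flat$.

If $j\ge1$, let $p_j$ be the homogeneous part of $p$ of degree $j$. Apply Theorem C to its $O(d)$ coefficients in this basis. We get $q\le L^{1/2}$ and $q^jp_j=\epsilon+\gamma$, where $\epsilon$ and $\gamma$ are $\mathfrak h$-valued forms of degree $j$. The coefficients of $\gamma$ lie in $D\mathbb Z^d$, and those of $\epsilon$ have size at most $M^\flat L^{-c/d^2}$.

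For every $a$, the $\mathfrak h$-valued polynomial
$$p_a=(-\epsilon)*p(a+q\,\cdot)*(-\gamma)$$
has bounded degree, and has degree at most $j-1$ modulo $[\mathfrak h,\mathfrak h]$. Take $L'=\lfloor L^{c'/d^2}\rfloor$ with $c'$ small. Then $|F(p(a+qn))-F(p_a(n))|\le1/(4M)$ for $n\in[L']^r$. By (1.3), some $a\in[L-qL']^r$ satisfies
$$\mathbb E_{n\in[L']^r}\,g(a+qn)F(p_a(n))\ge1/(2M).$$

If $j=0$, write $p(0)=\xi+\zeta$ with $\xi,\zeta\in\mathfrak h$, $|\xi|\le M^\flat$ and $\zeta\in D\mathbb Z^d$. Replace $p$ by $(-\xi)*p*(-\zeta)$ and $F$ by $F(\xi*\cdot)$. The nilsequence is unchanged, the complexity is at most $M^\flat$ by Lemma 2.1, and $p$ now takes values in $[\mathfrak h,\mathfrak h]$.

After $O(1)$ of these operations we have $p=0$. Then $F\circ p$ is a nonnegative constant that has positive correlation with $g$ on the final grid. ∎

*Proof of Proposition 4.1.* Suppose that $S$ has density $\beta\ge\alpha$ and contains no such configuration. We find $c>0$ and $K\le\exp(\log^{O(1)}(1/\alpha))$ such that, if $\log L\ge K$, then $S$ has density at least $(1+c)\beta$ on a grid of side at least $L^{1/K}$. As $\Pi$ is homogeneous, the rescaled set again contains no configuration. This can be repeated only $O(\log(1/\alpha))$ times, so $\log L\le K^{O(\log(1/\alpha))}$, which proves the proposition.

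**Counting.** Take a prime $L_1\asymp L$ exceeding a large constant times $L$. Put $G=\mathbb F_{L_1}^r$, extend functions on $[L]^r$ by zero, and define
$$\Lambda(f_0,\dots,f_m)=\mathbb E_{v\in G,\ w\in\mathbb F_{L_1}^b}\prod_if_i(v+B_iw),\qquad\Lambda(f)=\Lambda(f,\dots,f).$$
If all $v+B_iw$ lie in $[L]^r$ modulo $L_1$, then by (ii) $w$ has an integer lift of size $O(L)$. Since $L_1/L$ is large, the configuration is then a genuine integer one. Hence $\Lambda(1_S)\ll1/L$. Also $\Lambda(1_{[L]^r})\ge c_0$ for a constant $c_0>0$.

Fix $j$. By (i), each $B_j-B_i$ with $i\ne j$ has a right inverse $E_i$ modulo $L_1$. Let $i(0),\dots,i(m)$ list the indices other than $j$, with one repetition. For $h_l\in G$, substitute
$$w\mapsto w+\sum_lE_{i(l)}h_l,\qquad v\mapsto v-\sum_lB_{i(l)}E_{i(l)}h_l.$$
Then (1.2) gives, for functions bounded by $1$,
$$|\Lambda(f_0,\dots,f_m)|\le\|f_j\|_{U^{m+1}(G)}.\tag{4.1}$$

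Let $\iota(v)=\sum_iv_iL_1^{i-1}$. A relation $v+v'=v''+v'''$ among points of $[L]^r$ holds in $G$ if and only if it holds in $\mathbb Z$ after applying $\iota$. So for $u$ supported on $[L]^r$ we have $\|u\|_{U^{m+1}(G)}\asymp\|u\circ\iota^{-1}\|_{U^{m+1}[L_1^r]}$.

Put $c=c_0/(16(m+1))$ and $\delta=c_1\alpha^{m+1}$, where $c_1$ is a sufficiently small constant. Lemma 2.3, with $s=m$, gives $\rho$ with $\exp(-\log^{O(1)}(1/\alpha))\le\rho\le\delta$ and the following property. Whenever $u:[L]^r\to[-1,1]$ has $\|u\|_{U^{m+1}(G)}\ge\delta$, we have $\mathbb E\,u\psi\ge\rho$ for a nilsequence $\psi$ of step and degree at most $m$, and of dimension and complexity at most $1/\rho$. Call such nilsequences *basic*. The constants $\pm1$ are basic. Here and below, expectations are over $[L]^r$.

**Approximation.** Start with $\phi=0$, and always write $\chi=(\phi-(1+2c)\beta)_+$. As long as $\mathbb E(1_S-\phi)\psi\ge\rho$ for a basic $\psi$ or for $\psi=-\chi$, replace $\phi$ by $\operatorname{clip}(\phi+\rho\psi)$. By (1.4) this stops within $\rho^{-2}$ steps.

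At the end, $\phi$ and $\chi$ are nilsequences on a direct sum of Lie algebras. They have dimension at most $\rho^{-O(1)}$ and complexity at most $\exp(\rho^{-O(1)})$. Moreover,
$$\|1_S-\phi\|_{U^{m+1}(G)}\le\delta,\qquad|\mathbb E\phi-\beta|\le\rho,\qquad\mathbb E1_S\chi\ge\mathbb E\phi\chi-\rho.$$
By (4.1) and telescoping, $\Lambda(\phi)\ll\delta$.

**The increment.** We claim that $\mathbb E\chi\ge c\beta$. Otherwise $\mathbb E(\phi-\beta)_+\le3c\beta$, and so $\mathbb E(\beta-\phi)_+\le4c\beta$. Then $\phi<\beta/2$ at no more than $8cL^r$ points of $[L]^r$. Hence
$$\Lambda(\phi)\ge(\beta/2)^{m+1}\big(c_0-8(m+1)c\big)=\tfrac12c_0(\beta/2)^{m+1},$$
which is a contradiction when $c_1$ is small.

Since $\phi\chi\ge(1+2c)\beta\chi$, it follows that
$$\mathbb E\big(1_S-(1+c)\beta\big)\chi\ge c^2\beta^2-\rho\ge\rho.$$
Lemma 4.2, applied to $g=\frac12(1_S-(1+c)\beta)$, gives the required grid with $K=\rho^{-O(1)}$. ∎

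## 5. A uniform lower bound on nilmanifolds

From now on $P$ is jointly intersective, and $s$ is the integer that Lemma 3.1 gives for $m$, $k$ and $\max\deg P_i$.

The $P_i$ have a common zero $y_*\in\mathbb C^k$. Otherwise, by the Nullstellensatz, the ideal they generate in $\mathbb Z[y]$ would contain a positive integer $n_0$, and they would have no common zero modulo $2n_0$. In particular, $P_i-P_j$ is nonconstant for $i\ne j$.

For an admissible $\mathfrak l$ and an integer $q\ge1$, let $\mathfrak u(\mathfrak l,q)\subset\mathfrak g^{m+1}$ be the span of the tuples
$$\big(\ell(x+P_i(y)/q)\big)_{i=0}^m\qquad(\ell\in\mathfrak l,\ x\in\mathbb R,\ y\in\mathbb R^k).$$
Let $\mathfrak h(\mathfrak l,q)$ be the subalgebra that it generates.

The space $\mathfrak u(\mathfrak l,q)$ is spanned by the coefficients of these polynomials in $(x,y)$, as $\ell$ runs over a basis. So $\mathfrak h(\mathfrak l,q)$ is rational. Its height is at most $M^\flat$ if $q$ and the heights of $\mathfrak l$ and of the structure constants are at most $M$.

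**Proposition 5.1.** *For $0<\beta\le1/10$ put $\kappa(\beta)=1/\exp_2(\log^C(1/\beta))$, where $C=C(P)$ is large. Let $(\mathfrak g,F)$ have any dimension and any finite complexity, with $F\ge0$. Let $\mathfrak l$ be admissible, let $q\ge1$, and put $\mathfrak h=\mathfrak h(\mathfrak l,q)$. Then*
$$\int_{\mathfrak h}F(X_0)\ge\beta\quad\Longrightarrow\quad\int_{\mathfrak h}F(X_0)F(X_1)\cdots F(X_m)\ge\kappa(\beta).$$
*If $P_1,\dots,P_m$ are linearly independent, one may take $\kappa(\beta)=\beta^{m+1}$.*

*Proof.* Replacing $\mathfrak l$ by $\{\ell(\cdot/q):\ell\in\mathfrak l\}$, we may assume $q=1$. Write $\mathfrak u=\mathfrak u(\mathfrak l,1)$ and $\Delta X=(X,\dots,X)$. Let $I$ denote the integral to be bounded.

**Step 1: the linear pattern.** Let $\nu(x)=(x,\dots,x^s)$, and let $U\subset(\mathbb R^s)^{m+1}$ be the span of all tuples $(\nu(x+P_i(y)))_i$. This is a rational subspace depending only on $P$.

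A linear form vanishing on $U$ gives a polynomial identity in $(x,y)$. Setting $y=y_*$ shows that the form vanishes on every $\Delta\nu(x)$. Hence $U$ contains the diagonal, and
$$U=\Delta\mathbb R^s\oplus U_0,\qquad U_0=\{u\in U:u_0=0\}.$$
Choose a $\mathbb Z$-basis for the integer points of $U_0$. This gives integer $s\times b$ matrices $B_0=0,B_1,\dots,B_m$ with $U_0=\{(B_iw)_i:w\in\mathbb R^b\}$. They satisfy condition (ii) of Proposition 4.1, because the integer points of a rational subspace form a direct summand of the integer lattice.

They also satisfy (i). Otherwise there would be $i\ne j$ and a nonzero polynomial $\pi$ with $\pi(0)=0$ such that $\pi(x+P_i(y))=\pi(x+P_j(y))$ identically. Choosing $y$ with $P_i(y)\ne P_j(y)$ shows that $\pi$ is periodic, which is impossible.

**Step 2: mapping the pattern to the Lie algebra.** For $\ell=\sum_{j=0}^s\ell_jx^j\in\mathfrak l$ and $v\in\mathbb R^s$, put
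$$\ell[v]=\sum_{j=1}^sv_j\ell_j\in\mathfrak l(0).$$
Thus $\ell(x)=\ell(0)+\ell[\nu(x)]$. Setting $(x,y)=(0,y_*)$ as in Step 1 shows that $\Delta\mathfrak l(0)\subset\mathfrak u$. Therefore
$$\mathfrak u=\Delta\mathfrak l(0)+\operatorname{span}\big\{(\ell[B_iw])_i:\ell\in\mathfrak l,\ w\in\mathbb R^b\big\}.\tag{5.1}$$

For $\lambda=(\ell^0,\dots,\ell^b)\in\mathfrak l^{b+1}$ and $V\in\mathbb Z^{s\times b}$ with columns $V_1,\dots,V_b$, put
$$\lambda[V]=\ell^0(0)+\sum_{t=1}^b\ell^t[V_t].$$
Let $W\in\mathbb Z^{b\times b}$ have $\det W\neq0$, and consider the rational linear map
$$\lambda\longmapsto\big(\lambda[V+B_iW]\big)_i=\Delta\lambda[V]+\sum_{t=1}^b\big(\ell^t[B_iW_t]\big)_i.$$
Varying $\ell^0$ alone gives all of $\Delta\mathfrak l(0)$, and the columns $W_t$ span $\mathbb R^b$. So by (5.1), the image of this map is exactly $\mathfrak u$.

Fix a rational basis of $\mathfrak l^{b+1}$. Let $\lambda$ be random, with independent coordinates uniformly distributed in $\sqrt2\cdot[R]$. By Corollary 2.6, for every such $V$ and $W$, as $R\to\infty$,
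$$\mathbb E_\lambda\prod_{i=0}^mF(\lambda[V+B_iW])\to I,\qquad\mathbb E_\lambda F(\lambda[V])\to\int_{\mathfrak h}F(X_0)\ge\beta.\tag{5.2}$$

**Step 3: averaging.** The maps $W\mapsto B_iW$ from $\mathbb Z^{b\times b}$ to $\mathbb Z^{s\times b}$ satisfy (i) and (ii), column by column. Choose $L\le\exp_2(\log^{O(1)}(1/\beta))$ so that Proposition 4.1 applies to them with $\Pi=\det$ and density $\beta/4$. Put
$$S_\lambda=\{V\in[L]^{s\times b}:F(\lambda[V])\ge\beta/4\}.$$
By (5.2), the expected density of $S_\lambda$ is at least $3\beta/4-o(1)$. So $S_\lambda$ has density at least $\beta/4$ with probability at least $\beta/2-o(1)$. In that event it contains a configuration $(V+B_iW)_i$ with $\det W\ne0$.

The grid $[L]^{s\times b}$ contains at most $L^{O(1)}$ such configurations. Summing (5.2) over them gives
$$L^{O(1)}I\ge(\beta/2)(\beta/4)^{m+1},$$
which is the required bound.

**The independent case.** We claim that $U=(\mathbb R^s)^{m+1}$. Otherwise $\sum_i\pi_i(x+P_i(y))=0$ for some polynomials $\pi_i$ without constant term, not all zero. Let $j\ge1$ be their largest degree, and let $a_i$ be the coefficient of $x^j$ in $\pi_i$.

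Comparing coefficients of $x^j$ gives $\sum_ia_i=0$. Comparing coefficients of $x^{j-1}$ shows that $\sum_ia_iP_i$ is constant, and evaluating at $y_*$ shows that this constant is zero. By independence all $a_i=0$, a contradiction.

Hence $(V,W)\mapsto(V+B_iW)_i$ is a linear bijection onto $(\mathbb Z^{s\times b})^{m+1}$. For any $L$, only an $O(1/L)$ proportion of the tuples in $([L]^{s\times b})^{m+1}$ have $\det W=0$. By (5.2) and Hölder's inequality,
$$I+O(1/L)\ge\liminf_{R\to\infty}\mathbb E_\lambda\big(\mathbb E_{V\in[L]^{s\times b}}F(\lambda[V])\big)^{m+1}\ge\beta^{m+1}.$$
Now let $L\to\infty$. ∎

## 6. The iteration

Let $A\subset[N_0]$ have density at least $\alpha$, where $0<\alpha\le1/10$. Suppose that $A$ contains no configuration (1.1) with distinct terms. With $C$ from Lemma 3.1 and $\rho(\cdot)$ from Lemma 2.3, put
$$\kappa=\kappa(\alpha/4),\quad\delta=\frac{\kappa}{4(m+1)},\quad\delta_1=\frac{\delta^C}4,\quad\rho=\rho(\delta_1),\quad\tau=\frac{\delta_1\rho^2}{2(s+1)}.$$
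Then $\kappa\le\alpha/8$ and $1/\tau\le\exp(\log^{O(1)}(1/\kappa))$. These parameters stay fixed throughout.

A *state* consists of:

- a progression $a_0+q[N]\subset[N_0]$;
- a pair $(\mathfrak g,F)$ with $F\ge0$;
- an admissible $\mathfrak l$ and an element $p\in\mathfrak l$.

Its *length* is $N$. It has *size at most $M$* if $q$, the complexity of $(\mathfrak g,F)$ and the height of $\mathfrak l$ are all at most $M$. For $n\in[N]$ write $f(n)=1_A(a_0+qn)$ and $\phi(n)=F(p(n))$. The *score* of the state is
$$\Psi=\mathbb E_{n\in[N]}\Big(2f(n)-\big(f(n)-\phi(n)\big)^2\Big).$$
Note that $\Psi\le2\,\mathbb Ef\le2$.

**Proposition 6.1.** *Consider a state with $\dim\mathfrak g\le d$, size at most $M$, length $N\ge M^\sharp$ and score $\Psi\ge\alpha$, where $M\ge1/\tau$. Then there is a state of size at most $M^\sharp$, length at least $N^c$ and score $\Psi'$ for which one of the following holds:*

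*(a) $\mathfrak g$ is unchanged, $\dim\mathfrak l$ has decreased, and $\Psi'\ge\Psi-1/M$;*

*(b) $\dim\mathfrak g$ and $\dim\mathfrak l$ have each increased by at most $1/\tau$, and $\Psi'\ge\Psi+\tau$.*

*Proof.* Choose $y_q\in[q]^k$ with $q\mid P_i(y_q)$ for all $i$, and put
$$R_i(z)=P_i(y_q+qz)/q\in\mathbb Z[z].$$
These polynomials have nonconstant pairwise differences and coefficients of size at most $M^{O(1)}$. They vanish at $z_*=(y_*-y_q)/q$. The support of $f$ contains no configuration $(x+R_i(z))_i$ with distinct terms.

Let $e=\max\deg P_i$, $T=\lfloor N^{1/(2e)}\rfloor$ and $\Omega=[N]\times[T]^k$. The polynomial
$$\mathbf p(x,z)=\big(p(x+R_i(z))\big)_{i=0}^m$$
takes values in $\mathfrak h=\mathfrak h(\mathfrak l,q)$. The functions $\Phi_1=F(X_0)$ and $\Phi_2=\prod_iF(X_i)$ on $\mathfrak g^{m+1}$ have complexity $O(M)$. We distinguish two cases, according to whether
$$\Big|\mathbb E_\Omega\,\Phi_j(\mathbf p)-\int_{\mathfrak h}\Phi_j\Big|\le1/M\qquad\text{for }j=1,2.\tag{6.1}$$

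**Case 1: (6.1) fails.** Lemma 2.5, applied with $M^\flat$ in place of $M$, gives a form $\eta$. Define a linear map $\Theta:\mathfrak l\to\mathbb R[x,z]$, of height at most $M^\sharp$, by
$$(\Theta\ell)(x,z)=\eta\big((\ell(x+R_i(z)))_i\big).$$
Since $\eta$ vanishes on $[\mathfrak h,\mathfrak h]$, the map $\Theta$ vanishes on brackets. Hence $\Theta(\ell*\ell')=\Theta\ell+\Theta\ell'$. Also $\Theta\neq0$, since otherwise $\eta$ would vanish on $\mathfrak u(\mathfrak l,q)+[\mathfrak h,\mathfrak h]=\mathfrak h$. Furthermore, $\Theta$ commutes with translation in $x$, and
$$\Theta(\ell(0))\ \text{ is the constant }\ (\Theta\ell)(0,z_*).\tag{6.2}$$
It follows that $\mathfrak k=\ker\Theta$ is a proper admissible subspace of $\mathfrak l$, of height at most $M^\sharp$.

We now factorise $p_a=p(a+\cdot)\in\mathfrak l$ for every $a\in[N]$. Let $\bar\Theta$ be $\Theta$ followed by deletion of the constant term. It takes values in a space of polynomials of bounded degree. Let $\sigma$ be a linear map from that space to $\mathfrak l$, of height at most $M^\sharp$, with $\bar\Theta\sigma\bar\Theta=\bar\Theta$.

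By Lemma 2.5(2) at the point $(a,0)$, we have $\bar\Theta p_a=\theta_1+\theta_2$, where $\theta_1$ has coefficients of size at most $T^{-c}$ and $\theta_2$ has integer coefficients. Put
$$\epsilon=\sigma\theta_1,\qquad\ell=p_a-\sigma\theta_1-\sigma\theta_2.$$
Then $\bar\Theta\ell=0$. So $\Theta\ell$ is constant, and (6.2) gives $\Theta\ell=\Theta(\ell(0))$.

Using a basis of $\mathfrak l(0)$ made of integer vectors of size at most $M^\flat$, write $\ell(0)=\xi+\zeta$ with $\xi,\zeta\in\mathfrak l(0)$, $|\xi|\le M^\flat$ and $\zeta\in\mathbb Z^d$. Put $\gamma=\sigma\theta_2+\zeta$. Then $\epsilon,\xi,\gamma\in\mathfrak l$ and $\Theta p_a=\Theta\epsilon+\Theta\xi+\Theta\gamma$. Consequently
$$p_a=\epsilon*\xi*p'*\gamma\qquad\text{for some }p'\in\mathfrak k.$$

The coefficients of $\gamma$ have a common denominator at most $M^\sharp$ that does not depend on $a$. So Lemma 2.1(2) gives an integer $Q\le M^\sharp$ that does not depend on $a$. Let $N'=\lfloor N^{c'}\rfloor$, with $c'$ a small constant. For $n\in[N']$,
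$$|\epsilon(Qn)|\le M^\sharp T^{-c}(N')^s\le\frac1{10M^2}.$$
Put $F'(X)=F(\xi*X*\gamma(0))$, which has complexity at most $M^\sharp$ by Lemma 2.1(1). Then
$$|\phi(a+Qn)-F'(p'(Qn))|\le\frac1{10M}\qquad(n\in[N']).\tag{6.3}$$

By (1.3), we can choose $a\in[N-QN']$ so that the mean of $2f-(f-\phi)^2$ on $a+Q[N']$ is at least $\Psi-1/(2M)$. For the new state take

- the progression $a_0+qa+qQ[N']$,
- the pair $(\mathfrak g,F')$, and
- the space $\{\ell(Q\,\cdot):\ell\in\mathfrak k\}$ with its element $p'(Q\,\cdot)$.

By (6.3), this state satisfies (a).

**Case 2: (6.1) holds.** For functions on $[N]$, extended by zero, put
$$\Lambda(f_0,\dots,f_m)=\frac1N\sum_x\mathbb E_{z\in[T]^k}\prod_if_i(x+R_i(z)).$$
On $[T]^k$ we have $|R_i|\le M^{O(1)}N^{1/2}$. So truncation to $[N]$ introduces errors of at most $M^{O(1)}N^{-1/2}$. Let $u=f-\phi$ on $[N]$, and recall that $\mathbb Ef\ge\Psi/2\ge\alpha/2$.

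If $\int_{\mathfrak h}\Phi_1<\alpha/4$, then (6.1) gives $\mathbb Eu\ge\alpha/4-1/M$. Hence $\Lambda(u,1_{[N]},\dots,1_{[N]})\ge\alpha/8\ge\delta$.

Otherwise, Proposition 5.1 and (6.1) give $\Lambda(\phi,\dots,\phi)\ge\kappa/2$. Only those $z$ with $R_i(z)=R_j(z)$ for some $i\ne j$ contribute to $\Lambda(f,\dots,f)$. So this count is $O(1/T)$, which is at most $\kappa/4$. We telescope the difference of the two counts into $m+1$ terms.

In either event, $|\Lambda(f_0,\dots,f_m)|\ge\delta$ for some functions bounded by $1$, one of which is $u$. Apply Lemma 3.1 with $M^{O(1)}$ in place of $M$. With $H=\lfloor T^{1/2}\rfloor$, it gives $Q\le M^{O(1)}$ such that
$$\sum_{a\in\mathbb Z}\|u(a+Q\,\cdot)\|_{U^{s+1}[H]}\ge4\delta_1N.$$
The values $a\notin[N-QH]$ contribute $O(QH)$. So the norm is at least $\delta_1$ for at least a $\delta_1$ proportion of $a\in[N-QH]$.

For each such $a$, Lemma 2.3 gives $(\mathfrak g_a,F_a)$, $\mathfrak l_a$ and $\tilde p_a\in\mathfrak l_a$ with $\mathbb E_{n\in[H]}u(a+Qn)F_a(\tilde p_a(n))\ge\rho$. For the other $a$, take $\mathfrak g_a=0$ and $F_a=0$. For each $a\in[N-QH]$, form the state with

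- the progression $a_0+qa+qQ[H]$,
- the function $\operatorname{clip}(F(X)+\rho F_a(X'))$ on $\mathfrak g\oplus\mathfrak g_a$, and
- the space $\{\ell(Q\,\cdot):\ell\in\mathfrak l\}\oplus\mathfrak l_a$ with its element $(p(a+Q\,\cdot),\tilde p_a)$.

These states have size at most $M^{O(1)}$, and both dimensions have grown by at most $(s+1)/\rho\le1/\tau$. By (1.3) and (1.4), their average score is at least
$$\Psi+\delta_1\rho^2-O(QH/N)\ge\Psi+\tau.$$
So one of them satisfies (b). ∎

*Proof of Theorems 1.1 and 1.2.* Start with the progression $[N_0]$ and with $\mathfrak g=\mathbb R$, $F=0$ and $\mathfrak l=0$. The score is the density of $A$, so it is at least $\alpha$. Take $M_0=\tau^{-4}$ as the initial size bound. Apply Proposition 6.1 for as long as possible, keeping the size bounds $M_j$ nondecreasing.

Suppose that at some time there have been $n_a$ steps of type (a) and $n_b$ of type (b). Since $\dim\mathfrak l\ge0$, we have $n_a\le n_b/\tau$. Therefore
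$$2\ge\Psi\ge\alpha+n_b\tau-n_a\tau^4\ge\alpha+n_b\tau/2.$$
So the condition $\Psi\ge\alpha$ never fails, and $n_b\le4/\tau$. There are thus at most $8\tau^{-2}$ steps in all, and we may take $d=5\tau^{-2}$ throughout.

After $j$ steps, the length and the size bound satisfy
$$\log N_j\ge c^j\log N_0,\qquad\log M_j\le\exp\big(j(2d)^{O(1)}\big)\log M_0.$$
The process can stop only because $N_j<M_j^\sharp$, and it stops for some $j\le8\tau^{-2}$. It follows that
$$\log_2N_0\le\tau^{-O(1)}\le\exp\big(\log^{O(1)}(1/\kappa)\big).$$

In general, Proposition 5.1 gives $\log(1/\kappa)\le\exp(\log^{O(1)}(1/\alpha))$. Hence $\log_4N_0\le\log^{O(1)}(1/\alpha)$, which is Theorem 1.1.

For linearly independent polynomials we may take $\kappa=(\alpha/4)^{m+1}$. Hence $\log_3N_0\le\log^{O(1)}(1/\alpha)$, which is Theorem 1.2. ∎
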